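\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\pGf}{\partial_\lambda G}
\newcommand{\pG}{\Lambda G}
\newcommand{\sr}{\bar\rho}
\newcommand{\bX}{\overline X}
\newcommand{\HD}{\operatorname{Hdim}}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Pm}{\mathsf P}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Hausdorff and packing measures of Floyd boundaries]{Hausdorff and packing measures of Floyd boundaries, with and without relative hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Floyd boundary of a finitely generated group, and its shortcut quotients, at the critical dimension. Whenever the boundary is non-trivial, its packing measure is positive, finite and comparable to the Patterson--Sullivan measure. On the other hand, the Floyd boundary has positive Hausdorff measure, or is doubling, if and only if it is the Gromov boundary of a hyperbolic group. For groups hyperbolic relative to virtually abelian subgroups we find the exact Hausdorff gauge.

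We also construct a finitely generated group which has non-trivial Floyd boundary and is not relatively hyperbolic. This answers a question of Olshanskii, Osin and Sapir.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The goal of this paper is to measure the Floyd boundary of a group in its own dimension, under no assumption except that this boundary is non-trivial.

Let $G$ be a group with a finite symmetric generating set $S$ and word metric $d$. Put $|g|=d(1,g)$ and $S_n=\{g:|g|=n\}$. For $\lambda\in(0,1)$ set
$$
\delta=\lim_{n\to\infty}\frac{\log\sharp S_n}{n},\qquad Q=-\frac{\delta}{\log\lambda}.
$$
Giving each edge $e$ of the Cayley graph the length $\lambda^{d(1,e)}$ defines the \emph{Floyd metric}. The points added by completion form the \emph{Floyd boundary} $\pGf$, which is \emph{non-trivial} if it has at least three points. Collapsing the classes of a $G$-invariant equivalence relation on $\pGf$ gives a metric space which we call a \emph{shortcut boundary} (Subsection \ref{SSFloyd}). The Floyd boundary itself is an example. If $G$ is relatively hyperbolic and $\lambda$ is close to $1$, the Bowditch boundary $\pG$ with its shortcut metric is another.

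A point $\xi$ of such a boundary $X$ is \emph{conical} if there are $g_n\in G$ such that, for each $\eta\ne\xi$, the pairs $(g_n\xi,g_n\eta)$ stay away from the diagonal. It is \emph{uniformly conical} if in addition $|g_ng_{n+1}^{-1}|$ is bounded. We denote these two sets of points by $X^c$ and $X^{uc}$.

Potyagailo and Yang \cite{PY} proved that the Floyd and Bowditch boundaries of a relatively hyperbolic group, and their sets of uniformly conical points, have Hausdorff dimension $Q$ when $\lambda$ is close to $1$. Mj and Yang \cite{MY} showed that every non-trivial Floyd boundary has dimension $Q$, and that so does its Myrberg limit set. Our first theorem passes from dimension to measure. We write $\Hm^Q$ and $\Pm^Q$ for the Hausdorff and packing measures, and $\mu$ for a Patterson--Sullivan measure of the word metric. The symbol $\asymp$ means equality up to a bounded factor.

\begin{thm}\label{ThmP}
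Let $G$ be any finitely generated group, let $\lambda\in(0,1)$, and let $X$ be a shortcut boundary with at least three points. Then:
\begin{enumerate}
\item $\HD X=\HD X^c=\HD X^{uc}=Q$, and the least number of balls of radius $r\le1$ covering $X$ is $\asymp r^{-Q}$.
\item $\Pm^Q(A)\asymp\mu(A)$ for all Borel sets $A\subset X$. In particular $0<\Pm^Q(X)<\infty$.
\item The set $X\setminus X^c$ is $\mu$-null and has packing dimension strictly less than $Q$.
\end{enumerate}
\end{thm}

By (1), $\Hm^Q(X)$ is finite. One might expect it to be positive, as it is for visual metrics on hyperbolic groups. For the Floyd metric this turns out to be the only case. Recall that $X$ is \emph{Ahlfors $Q$-regular} if some Borel measure gives mass $\asymp r^Q$ to every ball of radius $r\le 1$, and \emph{doubling} if each ball is covered by a bounded number of balls of half its radius.

\begin{thm}\label{ThmH}
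Let $G$ be a finitely generated group and $\lambda\in(0,1)$, and suppose that $\pGf$ is non-trivial. The following are equivalent:
\begin{enumerate}
\item $\Hm^Q(\pGf)>0$;
\item $\pGf$ is Ahlfors $Q$-regular;
\item $\pGf$ is doubling;
\item $G$ is hyperbolic and the natural map from its Gromov boundary onto $\pGf$ is injective.
\end{enumerate}
\end{thm}

For a hyperbolic group the injectivity in (4) is automatic when $\lambda$ is close to $1$ (see \cite[Appendix]{PY}). The next theorem treats the Bowditch boundary, and identifies the measure which replaces $\Hm^Q$ in the most classical examples.

\begin{thm}\label{ThmB}
Let $G$ be a non-elementary relatively hyperbolic group with non-empty peripheral system. Let $\lambda\in[\lambda_0,1)$, where $\lambda_0$ is the constant of Gerasimov's Floyd map theorem.
\begin{enumerate}
\item For $\pG$ with the shortcut metric, each of the conditions (1)--(3) of Theorem \ref{ThmH} holds if and only if all peripheral subgroups are virtually cyclic.
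\item Suppose that the peripheral subgroups are virtually abelian, of maximal rank $k$. Then on both $\pGf$ and $\pG$ the Hausdorff measure with gauge
$$
\psi(r)=r^Q\bigl(\log\log(1/r)\bigr)^{k-1}
$$
satisfies $\Hm^\psi\asymp\mu$. In particular it is positive and finite.
\end{enumerate}
\end{thm}

Thus for the fundamental group of a non-compact hyperbolic $n$-manifold of finite volume, the exact gauge is $r^Q(\log\log(1/r))^{n-2}$. Theorems \ref{ThmH} and \ref{ThmB} settle the question whether these boundaries are doubling, which is recorded as open in \cite{DY} and attributed there to \cite[Question 1.7]{PY}.

It remains to ask whether dropping relative hyperbolicity adds any new groups. This is a question of Olshanskii, Osin and Sapir \cite[Problem 7.11]{OOS}; see also \cite[Question 1]{Le}. Our last result shows that it does.

\begin{thm}\label{ThmEx}
There is a group $G$ with five generators such that $\pGf$ is non-trivial for every $\lambda\in[0.995,1)$, but $G$ is not hyperbolic relative to any collection of proper subgroups. Its Floyd boundary for the scaling function $(1+n)^{-2}$ is non-trivial as well.
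\end{thm}

The group is given by an explicit infinite presentation in Section \ref{SEx}, which can be read independently. We do not know whether there is a finitely presented example. We also do not determine an exact gauge for arbitrary peripheral subgroups; Proposition \ref{density} gives two-sided density estimates valid for every group.

\subsection{Historical remarks and motivations}
The measures $\mu$ go back to Patterson \cite{Pa}. For geometrically finite Kleinian groups, Sullivan \cite{Su} discovered that the ranks of the cusps decide whether they are Hausdorff or packing measures. Simmons \cite{Sim} studied general gauges in that setting, and Kim and Oh \cite{KO} give Hausdorff measure criteria in higher rank. These works concern metrics coming from symmetric spaces. For the word metric of a hyperbolic group, Coornaert \cite{Co} proved Ahlfors regularity of the visual boundary.

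Yang developed Patterson--Sullivan theory for word metrics on relatively hyperbolic groups \cite{Y1}. He also proved purely exponential growth, and a growth gap for barrier-free elements, for groups with contracting elements \cite{Y2}. Lemma \ref{shadowlemma} and Proposition \ref{gap} are versions of these results, with direct proofs adapted to shortcut metrics. In Theorem \ref{ThmP}(1), the upper bound is Bourdon's argument from \cite{PY}, and the lower bound uses a tree in the manner of \cite{BJ,PY,MY}. The closest predecessor of Theorem \ref{ThmH} is due to Dussaule and Yang \cite{DY}: the space of ends of an accessible infinitely-ended group is doubling only when the group is virtually free.

Our main tool is a multiplicity function $\Phi$, which counts the points of a sphere $S_n$ lying at distance of order $\lambda^n$ from one another. It controls the upper densities of $\mu$. The geometric core of Theorem \ref{ThmH} is that $\Phi$ is unbounded as soon as the two ends of some geodesic line coincide in $\pGf$.

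Gerasimov \cite{Ge} proved that non-elementary relatively hyperbolic groups have non-trivial Floyd boundary. Towards a converse, Levcovitz \cite{Le} showed that thick groups have trivial Floyd boundary. Das and Mj \cite{DM} found a non-relatively hyperbolic group with a weaker separation property, in which only quasi-geodesic paths are tested. Our use of a direct limit with growing finite subgroups is inspired by constructions of Dunwoody \cite{Du} and Minasyan \cite{Mi}.

\section{Preliminaries}

\subsection{Notations and conventions}
We write $f\prec g$ if $f\le Cg$, where $C$ depends only on the group, the metric and constants already fixed. The notation $O(1)$ has the same meaning. Put $a=(1-\lambda)^{-1}>1$, and note that $\lambda^Q=e^{-\delta}$. Geodesics are always geodesics of the word metric, parametrized by length.

The packing premeasure $\Pm^Q_0(A)$ is the limit as $\varepsilon\to0$ of $\sup\sum r_i^Q$, the supremum being over disjoint families of balls with centres in $A$ and radii $r_i\le\varepsilon$. Then $\Pm^Q(A)=\inf\{\sum_j\Pm_0^Q(A_j):A\subset\bigcup_j A_j\}$. Packing dimension is countably stable and is at most the upper box dimension.

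We use the following standard facts; the first follows from the $5r$-covering theorem \cite[Theorem 1.2]{He}, and the second is the mass distribution principle.

\begin{lem}\label{RT}
Let $\mu$ be a finite Borel measure on a compact metric space, and $\psi$ a gauge with $\psi(2r)\prec\psi(r)$. Put $D(\xi)=\limsup_{r\to0}\mu(B(\xi,r))/\psi(r)$. If $D\ge t$ on $A$, then $\Hm^\psi(A)\prec t^{-1}\mu(A)$. If $D\le t$ on $A$, then $\mu(A)\prec t\,\Hm^\psi(A)$.
\end{lem}

\subsection{Floyd and shortcut metrics}\label{SSFloyd}
For $o\in G$, let $\rho_o$ be the Floyd metric in which an edge $e$ has length $\lambda^{d(o,e)}$ \cite{Fl}. Given a $G$-invariant equivalence relation $\omega$ on $\pGf$, define on the compact space $G\cup\pGf$
$$
\sr_o(x,y)=\inf\Bigl\{\sum_{i=1}^n\rho_o(x_i,y_i):\ x_1=x,\ y_n=y,\ (y_i,x_{i+1})\in\omega\Bigr\}.
$$
For $x\in G$ and $y\neq x$ we have $\sr_1(x,y)\ge\lambda^{|x|}$. Identifying points at distance zero therefore gives a compact space $\bX=G\sqcup X$ in which the points of $G$ are isolated. We call $(X,\sr_1)$ a \emph{shortcut boundary}. For trivial $\omega$ we recover $(\pGf,\rho_1)$. By \cite{Ge,GP}, for a relatively hyperbolic group there is $\lambda_0<1$ such that for $\lambda\ge\lambda_0$ there is an equivariant Floyd map $\pGf\to\pG$, and the shortcut boundary of its kernel is $\pG$.

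Balls $B(z,r)$ are open and taken for $\sr_1$. Directly from the definitions,
\begin{equation}\label{basept}
\sr_{go}(gx,gy)=\sr_o(x,y),\qquad \sr_v\le\lambda^{-d(v,w)}\sr_w .
\end{equation}
Every geodesic ray converges in $\bX$, and every point of $X$ is the end of a ray from any given vertex. If a vertex $y$ lies on a geodesic from $o$ to $z\in\bX$, then
\begin{equation}\label{radial}
\sr_o(y,z)\le a\lambda^{d(o,y)}.
\end{equation}

\begin{lem}[Visibility lemma \cite{Ka}]\label{vis}
There is a function $\varphi$ such that a geodesic whose endpoints $x,y$ satisfy $\sr_v(x,y)\ge\kappa>0$ passes through a vertex within distance $\varphi(\kappa)$ of $v$.
\end{lem}

Karlsson \cite{Ka} also proved that $G$ acts on $\pGf$ as a convergence group. The boundary has exactly two points only if $G$ is virtually cyclic. If it has at least three, the action is minimal and $G$ contains a non-abelian free group. Until the end of Section \ref{SProofs} we assume $\sharp X\ge3$. Thus $\delta>0$, the action on $X$ is minimal, and no point of $\bX$ is fixed by $G$.

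\subsection{Shadows}
For $v\in G$ and $\kappa>0$, the \emph{shadow} of $v$ is the open set
$$
\Pi_\kappa(v)=\{z\in\bX:\ \sr_v(1,z)>\kappa\}.
$$

\begin{lem}\label{shadows}
Let $z\in\Pi_\kappa(v)$. With constants depending on $\kappa$, the following hold.
\begin{enumerate}
\item We have $\sr_1(v,z)\prec\lambda^{|v|}$. If $z\in G$, then $|z|\ge|v|+d(v,z)-2\varphi(\kappa)$.
\item If also $z\in\Pi_\kappa(w)$, then $d(v,w)\le\bigl||v|-|w|\bigr|+4\varphi(\kappa)$.
\item $B(z,\kappa\lambda^{|v|}/2)\subset\Pi_{\kappa/2}(v)$.
\item If $\sr_v(z,z')<\kappa/2$, then $z'\in\Pi_{\kappa/2}(v)$ and $\sr_1(z,z')\prec\lambda^{|v|}\sr_v(z,z')$.
\end{enumerate}
\end{lem}

\begin{proof}
Every geodesic from $1$ to $z$ passes within $\varphi(\kappa)$ of $v$. With \eqref{radial} this gives (1) and (2), while (3) follows from \eqref{basept}.

For (4), take a chain from $z$ to $z'$ of total $\rho_v$-length less than $\kappa/2$, and approximate its links by edge paths. For a fine enough approximation, all vertices of these paths lie in $\Pi_{\kappa/2}(v)$. By (1), the $\rho_1$-length of each of their edges is at most $\lambda^{|v|-2\varphi(\kappa/2)}$ times its $\rho_v$-length. Now pass to the limit and take the infimum over chains.
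\end{proof}

If $\xi\in X$ lies in $\Pi_\kappa(v_i)$ for a sequence of distinct $v_i$, then $\xi$ is conical. Indeed $v_i\to\xi$ by (1), so any $\eta\ne\xi$ lies in only finitely many $\Pi_{\kappa/2}(v_i)$. Hence $\sr_1(v_i^{-1}\xi,v_i^{-1}\eta)\ge\kappa/2$ for large $i$. If $d(v_i,v_{i+1})$ is bounded, then $\xi$ is uniformly conical.

\section{Patterson--Sullivan measures and packing measures}

\subsection{Shadow Lemma}
The sequence $\sharp S_n$ is submultiplicative, so $\sharp S_n\ge e^{\delta n}$, and $\Theta(s)=\sum_g e^{-s|g|}$ tends to infinity as $s\downarrow\delta$. A \emph{Patterson--Sullivan measure} $\mu$ is a weak limit on $\bX$, along a sequence $s\downarrow\delta$, of
$$
\mu_s=\frac1{\Theta(s)}\sum_{g\in G}e^{-s|g|}\,\mathrm{Dirac}(g).
$$
It is a probability measure carried by $X$.

\begin{lem}[Shadow Lemma]\label{shadowlemma}\
\begin{enumerate}
\item Let $U\subset\bX$ be open and $A\subset S_n$. If all but finitely many $g\in U\cap G$ are joined to $1$ by a geodesic meeting $A$, then $\mu(U)\le e^{-\delta n}\,\sharp A$.
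\item For Borel sets $A\subset\Pi_\kappa(v)$ we have $\mu(A)\prec e^{-\delta|v|}\mu(v^{-1}A)$, with a constant depending on $\kappa$.
\item There is $\kappa_0>0$ such that $\mu(v^{-1}\Pi_{\kappa_0}(v))\succ1$ and $\mu(\Pi_{\kappa_0}(v))\succ e^{-\delta|v|}$ for all $v\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set of $g$ with $|g|=|y|+d(y,g)$ has $\mu_s$-mass at most $e^{-s|y|}$. Finite sets have mass tending to $0$, and $\mu(U)\le\liminf\mu_s(U)$.

(2) By Lemma \ref{shadows}(1), $\mu_s(\{g\})\prec e^{-s|v|}\mu_s(\{v^{-1}g\})$ for $g\in\Pi_\kappa(v)$. This passes to the limit, by testing on functions with compact support in $\Pi_\kappa(v)$.

(3) Since $|vg|\le|v|+|g|$, we have $\mu(vA)\ge e^{-\delta|v|}\mu(A)$ for every Borel set $A$. So the support of $\mu$ is invariant, hence equal to $X$. Choose $\xi_1,\xi_2\in X$ and $\kappa_0$ with $\sr_1(\xi_1,\xi_2)>4\kappa_0$. The set $v^{-1}\Pi_{\kappa_0}(v)=\{z:\sr_1(v^{-1},z)>\kappa_0\}$ contains one of the two balls $B(\xi_i,\kappa_0)$. Both estimates follow.
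\end{proof}

The shadows $\Pi_{\kappa_0}(v)$, $v\in S_n$, have bounded overlap by Lemma \ref{shadows}(2). If $v\in S_n$ lies on a ray from $1$ to $\xi$, then $\Pi_{\kappa_0}(v)$ lies within distance $\prec\lambda^n$ of $\xi$. Therefore
\begin{equation}\label{lower}
\sharp S_n\asymp e^{\delta n},\qquad \mu(B(\xi,r))\succ r^Q\quad(\xi\in X,\ 0<r\le1).
\end{equation}
For each $y\in G$ fix a point $\xi_y\in X\cap\Pi_{\kappa_0}(y)$. Parts (2) and (3) of Lemma \ref{shadows} give the following.

\begin{lem}\label{sep}
A set of diameter less than $\kappa_0\lambda^n/2$ contains $\xi_y$ for only a bounded number of $y\in S_n$.
\end{lem}

\subsection{A growth gap}
The next proposition says that a typical point lies in shadows at most scales.

\begin{prop}\label{gap}
There are $\kappa_1>0$ and $\epsilon\in(0,\delta)$ with the following property. Let $Y_{m,n}$ be the set of $\xi\in X$ lying in no shadow $\Pi_{\kappa_1}(v)$ with $m\le|v|\le m+n$. Then $\mu(Y_{m,n})\prec e^{-\epsilon n}$, and $Y_{m,n}$ is covered by $\prec e^{\delta(m+n)-\epsilon n}$ balls of radius $2a\lambda^{m+n}$.
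\end{prop}

\begin{proof}
Put $R=\varphi(\kappa_0/2)$ and $\kappa_1=\lambda^R\kappa_0/8$, and fix an integer $L$ with $2a\lambda^L\le\kappa_1$. Call a geodesic $\gamma$ \emph{flat} if
$$
\sr_{\gamma(t)}(\gamma(t-L),\gamma(t+L))\le3\kappa_1
$$
for each integer $t$ for which this makes sense. By \eqref{radial}, replacing $\gamma(t\pm L)$ by the endpoints of any geodesic containing $\gamma$ changes the left side by at most $\kappa_1$. Let $W_n$ be the set of endpoints of flat geodesics of length $n$ starting at $1$, and let $W=\bigcup W_n$. Subsegments and translates of flat geodesics are flat, so $\sharp W_n$ is submultiplicative.

\begin{claim}
The shadows $\Pi_{\kappa_0}(x)$, $x\in W$, have bounded overlap.
\end{claim}

Suppose that $\xi\in\Pi_{\kappa_0}(x)\cap\Pi_{\kappa_0}(x')$, where $x,x'\in W$, $|x|\ge L+R$ and $|x'|\ge|x|+T$. Then $\sr_x(x',\xi)\le\lambda^{-|x|}\sr_1(x',\xi)\prec\lambda^T$. For a large constant $T\ge L+R$ this gives $\sr_x(1,x')>\kappa_0/2$. A flat geodesic $\gamma$ from $1$ to $x'$ thus has a vertex $\gamma(t)$ within $R$ of $x$. We have $L\le t\le|x'|-L$ and $\sr_{\gamma(t)}(1,x')>\lambda^R\kappa_0/2=4\kappa_1$, contrary to flatness. So, apart from finitely many short elements, the $x\in W$ whose shadows contain $\xi$ have lengths in an interval of size $T$. The Claim follows from Lemma \ref{shadows}(2).

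By the Claim and the Shadow Lemma, $\sum_n e^{-\delta n}\sharp W_n<\infty$. Hence $\sharp W_n<e^{\delta n}$ for some $n\ge1$, and submultiplicativity yields $\sharp W_n\prec e^{(\delta-\epsilon)n}$ for some $\epsilon\in(0,\delta)$.

Let $U$ be the open set of $z\in\bX$ such that $\sr_v(1,z)<2\kappa_1$ whenever $m\le|v|\le m+n$. It contains $Y_{m,n}$. A geodesic of length at least $m+n$ from $1$ to a point of $U$ is flat on $[m,m+n]$. So it meets $S_mW_n\cap S_{m+n}$, a set with $\prec e^{\delta(m+n)-\epsilon n}$ elements. Lemma \ref{shadowlemma}(1) and \eqref{radial} give the two assertions.
\end{proof}

\subsection{Proof of Theorem \ref{ThmP}}
\textbf{(3)} Let $X^*\subset X^c$ be the set of points lying in infinitely many shadows $\Pi_{\kappa_1}(v)$. Its complement is $\bigcup_m\bigcap_nY_{m,n}$. By Proposition \ref{gap}, each $\bigcap_nY_{m,n}$ is $\mu$-null and has upper box dimension at most $-(\delta-\epsilon)/\log\lambda<Q$.

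\textbf{(2)} By \eqref{lower}, $\Pm^Q_0(A)\prec\mu(A)$ for closed $A$. Hence $\Pm^Q(A)\prec\mu(A)$ for open sets, which are increasing unions of closed sets, and then for all Borel sets by outer regularity of $\mu$.

Conversely, by Lemmas \ref{shadows}(3) and \ref{shadowlemma}(2), each $\xi\in X^*$ admits arbitrarily small $r$ with $\mu(B(\xi,5r))\prec r^Q$. By the $5r$-covering theorem, any $A\subset X^*$ has outer $\mu$-measure $\prec\Pm_0^Q(A)$. Since $\mu(X^*)=1$, countable subadditivity gives $\mu\prec\Pm^Q$.

\textbf{(1)} The covering estimate follows from \eqref{radial}, \eqref{lower} and Lemma \ref{sep}. It gives $\HD X\le Q$, so it remains to bound $\HD X^{uc}$ from below.

Put $\kappa=\kappa_0/2$ and let $L$ be a large integer; the constants below do not depend on $L$. Fix $v\in G$. If a geodesic from $1$ to a point of $v^{-1}\Pi_{\kappa_0}(v)$ passes through $g\in S_L$, then $vg\in\Pi_\kappa(v)$ by \eqref{radial}. So parts (1) and (3) of Lemma \ref{shadowlemma} provide $\succ e^{\delta L}$ elements $w\in\Pi_\kappa(v)$ with $d(v,w)=L$. They satisfy
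$$
|v|+L-2\varphi(\kappa)\le|w|\le|v|+L .
$$
For $z\in\Pi_{\kappa/4}(w)$ we have $\sr_v(w,z)\le\lambda^{-|v|}\sr_1(w,z)\prec\lambda^L$. Thus $\Pi_{\kappa/4}(w)\subset\Pi_{3\kappa/4}(v)$. By Lemma \ref{shadows}(2) we can select $J$ of these elements whose shadows $\Pi_{\kappa/4}(w)$ are disjoint, where $J\asymp e^{\delta L}$ is independent of $v$. Call them the children of $v$.

Starting from $v_0=1$ we obtain a tree. Each branch $(v_i)$ converges to a point $\xi\in X\cap\bigcap_i\Pi_{\kappa/2}(v_i)$, which is uniformly conical. As $|v_i|\le iL$, the ball $B(\xi,\kappa\lambda^{iL}/4)$ lies in $\Pi_{\kappa/4}(v_i)$, and these shadows are disjoint within each generation. So the image of the uniform measure on branches gives this ball mass at most $J^{-i}$. By the mass distribution principle, $\HD X^{uc}\ge-\log J/(L\log\lambda)$. The right side tends to $Q$ as $L\to\infty$. \qed

\section{Multiplicity and Hausdorff measures}

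\subsection{The multiplicity function}
\begin{defn}
For $x\in G$ and $K>0$ let
$$
E_K(x)=\{y\in S_{|x|}:\ \sr_1(x,y)\le K\lambda^{|x|}\},\qquad E(x)=E_{3a}(x).
$$
The \emph{multiplicity function} of $X$ is $\Phi(m)=\max\{\sharp E(x):|x|\le m\}$, for real $m\ge0$.
\end{defn}

The choice of $3a$ is immaterial. Fix $j$ with $K\lambda^j\le a$ and move $x$ and each $y\in E_K(x)$ by $j$ steps along a geodesic towards $1$. If $x'$ is the image of $x$, then by \eqref{radial} this maps $E_K(x)$ into $E(x')$ with bounded fibres. Hence, for each fixed $K$,
\begin{equation}\label{stepback}
\sharp E_K(x)\prec\Phi(|x|).
\end{equation}

Let $x\in S_n$ lie on a ray from $1$ to $\xi\in X$. By \eqref{radial}, a geodesic from $1$ to an element $g\in B(\xi,\lambda^n)$ with $|g|\ge n$ meets $E(x)$. So Lemma \ref{shadowlemma}(1) gives
\begin{equation}\label{upper}
\mu(B(\xi,\lambda^n))\le\Phi(n)e^{-\delta n}.
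\end{equation}
The next lemma shows that this bound is attained near every point and at every scale.

\begin{lem}[Heavy balls]\label{heavy}
There is $C_1>1$ such that for all $\xi\in X$, $k\in\mathbb N$ and $m\ge0$ there are $\zeta\in X\cap B(\xi,C_1\lambda^k)$ and $s\in[C_1^{-1}\lambda^{k+m},C_1\lambda^k]$ with
$$
\mu(B(\zeta,s))\ge C_1^{-1}\Phi(m)s^Q .
$$
\end{lem}

\begin{proof}
No point of $\bX$ is fixed by $G$. By compactness of $\bX\times\bX$, there are a finite set $F_0\subset G$ and $\kappa_2>0$ such that for all $z,x\in\bX$ some $f\in F_0$ satisfies $\sr_1(f^{-1}z,x)>\kappa_2$.

Choose $x$ with $n:=|x|\le m$ and $\sharp E(x)=\Phi(m)$. If $3a\lambda^n\ge\kappa_2/2$, then $\Phi(m)\prec1$ and \eqref{lower} suffices. Otherwise, let $v\in S_k$ lie on a ray from $1$ to $\xi$. Choose $f\in F_0$ for the pair $(v^{-1},x)$ and put $w=vf$, so that $wx\in\Pi_{\kappa_2}(w)$. For $y\in E(x)$ we have $\sr_w(wx,wy)\le3a\lambda^n<\kappa_2/2$. By parts (4) and (1) of Lemma \ref{shadows},
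$$
\sr_1(wx,wy)\prec\lambda^{k+n},\qquad|wy|=k+n+O(1).
$$
The $\Phi(m)$ shadows $\Pi_{\kappa_0}(wy)$ therefore have bounded overlap and measures $\succ e^{-\delta(k+n)}$. They all lie in a ball about $\zeta=\xi_{wx}$ of radius $s\asymp\lambda^{k+n}$. Finally, the consecutive distances between $\xi,v,w,wx,\zeta$ are all $\prec\lambda^k$.
\end{proof}

\subsection{Upper densities}
Write $\ell(r)=\log\log(1/r)$ for small $r$.

\begin{prop}\label{density}
There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item For $\mu$-almost every $\xi$ and all small $r$, we have $\mu(B(\xi,r))\le Cr^Q\Phi(C\ell(r))$.
\item There is a set $Z\subset X$, of zero Hausdorff measure for the gauge $r^Q(\log(1/r))^{1/4}$, such that every $\xi\in X\setminus Z$ satisfies $\mu(B(\xi,r))>c\,r^Q\Phi(c\,\ell(r))$ for arbitrarily small $r$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply the Borel--Cantelli lemma to the sets $Y_{m,n}$ with $n=\lceil2\epsilon^{-1}\log m\rceil$. For almost every $\xi$ and all large $N$, we get $v$ with $\xi\in\Pi_{\kappa_1}(v)$ and
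$$
\lambda^{N-|v|}\le\kappa_1/2,\qquad N-|v|\prec\log N.
$$
The ball $B=B(\xi,\lambda^N)$ lies in $\Pi_{\kappa_1/2}(v)$, and $v^{-1}B\subset B(v^{-1}\xi,\lambda^{N-|v|})$ by \eqref{basept}. Lemma \ref{shadowlemma}(2) and \eqref{upper} give $\mu(B)\prec\Phi(N-|v|)e^{-\delta N}$, as required.

(2) Take $c<\min\{2^{-Q}C_1^{-1},1/(8\delta)\}$. For small $r_0>0$, let $F$ be the set of $\xi\in X$ with $\mu(B(\xi,r))\le c\,r^Q\Phi(c\,\ell(r))$ for all $r<r_0$. It is enough to show that $F$ is null for the stated gauge.

Let $K$ be a large integer, $m=2c\log K$ and $K\le k\le2K$. For $\xi\in F$, take $\zeta$ and $s$ from Lemma \ref{heavy}. Then $2s<r_0$ and $\ell(2s)\le2\log K$. Each $\zeta'\in X\cap B(\zeta,s)$ satisfies
$$
\mu(B(\zeta',2s))\ge C_1^{-1}\Phi(m)s^Q>c\,(2s)^Q\Phi(c\,\ell(2s)).
$$
So $B(\zeta,s)$ misses $F$. Call $B(\zeta,s/2)$ the \emph{hole of level $k$} at $\xi$. It lies in $B(\xi,2C_1\lambda^k)$, and by \eqref{lower} its measure is $\succ\lambda^{kQ}e^{-\delta m}$. The distance from any of its points to $F$ is between $\lambda^{k+m}/(2C_1)$ and $2C_1\lambda^k$. Hence a point can lie in holes of at most $m+O(1)$ different levels.

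Choose a maximal $4C_1\lambda^k$-separated subset of $F$, and let $n_k$ be its cardinality. The holes of level $k$ at its points are disjoint. Adding the measures of these holes over all levels, we get
$$
\sum_{k=K}^{2K}n_k\lambda^{kQ}\prec(m+1)e^{\delta m}\prec K^{1/2}.
$$
So $n_k\lambda^{kQ}\prec K^{-1/2}$ for some $k\in[K,2K]$. Thus $F$ is covered by $n_k$ balls of radius $5C_1\lambda^k$, on which the gauge has sum $\prec K^{-1/4}$. Let $K\to\infty$.
\end{proof}

\begin{prop}\label{criterion}\
\begin{enumerate}
\item The following are equivalent: $\Phi$ is bounded; $X$ is Ahlfors $Q$-regular; $X$ is doubling; $\Hm^Q(X)>0$.
\item If $\Phi(m)\asymp m^j$ for $m\ge1$, then $\Hm^\psi\asymp\mu$ for $\psi(r)=r^Q\ell(r)^j$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\Phi$ is bounded, then \eqref{lower} and \eqref{upper} give Ahlfors regularity, which implies the other two conditions.

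Suppose that $X$ is doubling, and let $x\in S_n$. The points $\xi_y$, $y\in E(x)$, lie in a ball of radius $\prec\lambda^n$. This ball is covered by a bounded number of sets of diameter less than $\kappa_0\lambda^n/2$. So $\sharp E(x)$ is bounded by Lemma \ref{sep}.

Suppose that $\Phi$ is unbounded. Then $\limsup_{r\to0}\mu(B(\xi,r))/r^Q=\infty$ on $X\setminus Z$, so $\Hm^Q(X\setminus Z)=0$ by Lemma \ref{RT}. Also $\Hm^Q(Z)=0$.

(2) We have $\Hm^\psi(Z)=0$. The upper $\psi$-density of $\mu$ is $\succ1$ outside $Z$ and is $\prec1$ almost everywhere. Apply Lemma \ref{RT}.
\end{proof}

\section{Proofs of Theorems \ref{ThmH} and \ref{ThmB}}\label{SProofs}

\subsection{Horocycles in the Floyd boundary}
In this subsection $X=\pGf$ and $\sr=\rho$. A \emph{horocycle} is a bi-infinite geodesic whose two ends converge to the same point of $\pGf$.

\begin{prop}\label{horo}
If there is a horocycle, then $\Phi$ is unbounded.
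\end{prop}

\begin{proof}
Suppose that $\Phi$ is bounded. A \emph{$(k,D)$-configuration} is a tuple $(y_0,\dots,y_k)$ of points of $E(y_0)$ with pairwise word distances greater than $D$. If $\alpha$ is a horocycle with $\alpha(0)=1$, then $\alpha(-n)\in E(\alpha(n))$. So $(1,D)$-configurations exist for all $D$. Let $k\ge1$ be maximal such that $(k,D)$-configurations exist for all $D$, and fix $D$ for which there is no $(k+1,D)$-configuration.

\textbf{Step 1: a limit geodesic.}
For each $j$ take a $(k,4j)$-configuration $(y_0^j,\dots,y_k^j)$ in a sphere $S_{n_j}$; note that $n_j>2j$. Choose geodesics $\gamma_i^j$ from $1$ to $y_i^j$, and put $v_i^j=\gamma_i^j(n_j-j)$ and $v_j=v_0^j$. Since
$$
\rho_1(v_j,v_i^j)\le2a(\lambda^{n_j-j}-\lambda^{n_j})+3a\lambda^{n_j}\le3a\lambda^{n_j-j},
$$
the points $v_i^j$ form a $(k,2j)$-configuration. For $j\ge D$, the choice of $D$ shows that
\begin{equation}\label{local}
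y\in E(v_j)\ \text{ and }\ d(y,v_j)\le j\quad\Longrightarrow\quad d(y,v_j)\le D,
\end{equation}
because otherwise $y$ could be added to this configuration.

Pass to a subsequence so that $v_j^{-1}\gamma_0^j$ converges to a bi-infinite geodesic $\gamma$ with $\gamma(0)=1$, and the functions $z\mapsto|v_jz|-|v_j|$ converge pointwise to a function $\beta:G\to\Z$. Then $\beta$ is $1$-Lipschitz, $\beta(\gamma(t))=t$, and each vertex has a neighbour at which $\beta$ is smaller by $1$. Give an edge $[z,z']$ the \emph{$\beta$-length} $\lambda^{\min\{\beta(z),\beta(z')\}}$. For a fixed finite path and large $j$, the Floyd length of its translate by $v_j$ is $\lambda^{|v_j|}$ times its $\beta$-length. So \eqref{local} implies:

\smallskip
$(*)$ \emph{If $\beta(y)=0$ and $y$ is joined to $1$ by a path of $\beta$-length at most $3a$, then $|y|\le D$.}
\smallskip

\textbf{Step 2: $\gamma$ is a horocycle.}
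If not, then by \eqref{radial} there is $\kappa>0$ with $\rho_{v_j}(1,y_0^j)\ge2\kappa$ for large $j$. But $\rho_{v_j}(y_0^j,y_1^j)\le3a\lambda^j$ by \eqref{basept}. So $\gamma_1^j$ passes within $\varphi(\kappa)$ of $v_j$ for large $j$. This gives $2j<d(v_j,v_1^j)\le2\varphi(\kappa)$, which is absurd.

\textbf{Step 3: the contradiction.}
By Step 2, for some $m>D$ there is an edge path $z_0=\gamma(m),z_1,\dots,z_l=\gamma(-m)$ of Floyd length less than $\lambda^{D+2}$. In particular $|z_i|>D+2$ for all $i$. We prove by induction that
\begin{equation}\label{betaineq}
\beta(z_i)\ge|z_i|-D .
\end{equation}
This is clear for $i=0$. If it holds for the indices less than $i$, then $\beta(z)\ge|z|-D-2>0$ at all of $z_0,\dots,z_i$. So this subpath has $\beta$-length at most $1$. From $z_i$, descend in $\beta(z_i)$ steps to a vertex $y$ with $\beta(y)=0$. The segment $\gamma([0,m])$, the subpath and the descent each have $\beta$-length at most $a$. By $(*)$ we get $|y|\le D$, and \eqref{betaineq} follows. For $i=l$ it reads $-m\ge m-D$, which is false.
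\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmH}]
By Proposition \ref{criterion}, it suffices to show that (4) is equivalent to the boundedness of $\Phi$.

Suppose first that there is no horocycle. Then there is $\kappa>0$ such that
\begin{equation}\label{alltrans}
\rho_v(x,y)\ge\kappa\quad\text{for all }x\ne y\text{ in }G\text{ and all vertices }v\text{ of a geodesic }[x,y].
\end{equation}
Indeed, otherwise take a sequence of examples with $v=1$ and $\rho_1(x,y)\to0$. Then $|x|,|y|\to\infty$, and a subsequence of the geodesics converges to a horocycle. For any third vertex $z$, \eqref{alltrans} gives $\rho_v(x,z)\ge\kappa/2$ or $\rho_v(z,y)\ge\kappa/2$. By Lemma \ref{vis} geodesic triangles are uniformly thin, so $G$ is hyperbolic. Two distinct points of the Gromov boundary are joined by a geodesic, which is not a horocycle, so their images are distinct. With Proposition \ref{horo}, this shows that (4) holds if $\Phi$ is bounded.

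Conversely, (4) excludes horocycles, so \eqref{alltrans} holds. Let $y\in E(x)\setminus\{x\}$, and let $v$ be a vertex of $[x,y]$ nearest to $1$. Hyperbolicity gives $|x|-|v|\ge d(x,y)/2-O(1)$, while $\kappa\le\rho_v(x,y)\le3a\lambda^{|x|-|v|}$. Thus $d(x,y)$ is bounded, and so is $\Phi$.
\end{proof}

\subsection{Peripheral subgroups}
The first lemma holds for any shortcut boundary. Its proof is in the spirit of the study of groups with finitely many Busemann points \cite{RY}.

\begin{lem}\label{stab}
If $\Phi$ is bounded, then every finitely generated subgroup $P$ fixing a point $p\in X$ is virtually cyclic.
\end{lem}

\begin{proof}
Let $\gamma$ be a ray from $1$ to $p$. For $x\in P$, the integers $|x\gamma(t)|-t$ are non-increasing in $t$ and lie in $[-|x|,|x|]$. So they are eventually equal to a constant $c(x)$. For large $t$, the vertex $x\gamma(t)$ then lies on a geodesic ray from $1$ to $xp=p$.

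Take finitely many distinct $x\in P$ with the same value $c(x)=c$. For large $t$, the points $x\gamma(t)$ are distinct, lie in $S_{t+c}$, and are within $2a\lambda^{t+c}$ of each other. So there are at most $\sup\Phi$ of them. Hence $\sharp\{x\in P:|x|\le r\}\le(2r+1)\sup\Phi$. Thus $P$ has at most linear growth, and is virtually cyclic by \cite{Ju}.
\end{proof}

Now let $G$ and $\lambda$ be as in Theorem \ref{ThmB}, and let $\sr$ be the shortcut metric of $\pG$. The peripheral subgroups are finitely generated \cite{Os}. Fix finitely many representatives of their conjugacy classes, and call the left cosets of these \emph{horospheres}. Write $N_\epsilon$ for neighbourhoods in the word metric. We recall from \cite{GP} and \cite[Section 2]{PY} that there is $\epsilon>0$ with the following properties.
\begin{itemize}
\item[(a)] A geodesic with endpoints in a horosphere $Y$ lies in $N_\epsilon(Y)$.
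\item[(b)] For distinct horospheres, $N_\epsilon(Y)\cap N_\epsilon(Y')$ has uniformly bounded diameter.
\item[(c)] For each $R$ there is $\kappa\in(0,1)$ such that, if a vertex $v$ of a geodesic $\gamma=[x,y]$ satisfies $\sr_v(x,y)\le\kappa$, then the part of $\gamma$ within distance $R$ of $v$ lies in $N_\epsilon(Y)$ for some horosphere $Y$.
\end{itemize}
Fix $R$ larger than the bound in (b), and the corresponding $\kappa$. If $\gamma$ has length at least $2R$, consecutive vertices as in (c) determine the same horosphere.

\begin{lem}\label{abelian}
If the peripheral subgroups are virtually abelian of maximal rank $k$, then $\Phi(m)\asymp m^{k-1}$ for $m\ge1$, both for $\pGf$ and for $\pG$.
\end{lem}

\begin{proof}
Let $P$ be one of the representatives, and $\Z^j\le P$ a subgroup of finite index. By (a), the union of the geodesics joining points of $P$ is a connected graph on which $\Z^j$ acts freely and cocompactly. Its path metric agrees with $d$ on $P$. By the Bounded Distance Theorem (\cite{Bu}; \cite[Theorem 1.1]{CS} for length spaces), there is a norm on $\mathbb R^j$ with $|z|=\|z\|+O(1)$ for $z\in\Z^j$. By comparison of volumes, a shell $\{\,m\le\|z\|\le m+C\,\}$ of large fixed width contains $\asymp m^{j-1}$ lattice points.

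Since $\sr\le\rho$, it suffices to prove the lower bound for $\rho$ and the upper bound for $\sr$.

\textbf{Lower bound.} We may assume $j=k\ge2$. Join two lattice points $z,z'$ of the shell by a lattice path which follows the Euclidean rays through them out to norm $T$, and the sphere of norm $T$ in between. Its Floyd length is $\prec\lambda^m+T\lambda^T$, so $\rho_1(z,z')\prec\lambda^m$. Some sphere $S_n$ with $n=m+O(1)$ contains $\succ m^{k-1}$ of these points. By \eqref{stepback}, $\Phi(m+O(1))\succ m^{k-1}$.

\textbf{Upper bound.} Fix an integer $L$ with $3a\lambda^L\le\kappa/4$, and let $x\in S_n$ with $n\ge L+2R$. Choose $v$ of maximal length subject to $|v|\le n-L$ and $\sr_v(1,x)>\kappa/2$; the identity satisfies these conditions. Let $y\in E(x)$, and let $\gamma$ be a geodesic from $1$ to $y$. By \eqref{basept}, $\sr_w(x,y)\le\kappa/4$ whenever $|w|\le n-L$. Hence $y\in\Pi_{\kappa/4}(v)$. So $\gamma$ passes at bounded distance from $v$, and $d(v,y)=n-|v|+O(1)$.

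If $|v|=n-L$, this bounds $\sharp E(x)$. Otherwise, maximality of $v$ gives $\sr_{\gamma(t)}(1,y)\le\kappa$ for $|v|<t\le n-L$. These vertices lie in $N_\epsilon(Y)$ for a single horosphere $Y=gP$, and we may take $d(v,g)=O(1)$. Thus $y$ is at bounded distance from a point $gz$ with $z\in\Z^j\le P$ and $\|z\|=n-|v|+O(1)$. There are boundedly many choices of $(g,P)$ and $\prec n^{k-1}$ choices of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
By Lemma \ref{stab} and the case $k=1$ of Lemma \ref{abelian}, the multiplicity function of $\pG$ is bounded exactly when all peripheral subgroups are virtually cyclic. Both assertions now follow from Proposition \ref{criterion} and Lemma \ref{abelian}.
\end{proof}

\section{A non-relatively hyperbolic group with non-trivial Floyd boundary}\label{SEx}

\subsection{The group}
Let
$$
M=\langle h,c\mid chc^{-1}=h^2\rangle\times(\Z/2\wr\Z),
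$$
where the second factor is generated by an involution $z_0$ and the shift $e$. Put $z_k=e^kz_0e^{-k}$ and $A_k=\langle z_1,\dots,z_k\rangle\cong(\Z/2)^k$. In $M*\langle t\rangle$ define
$$
t_1=t,\qquad t_{k+1}=t_k\,h\,t_k^{-1}.
$$
Our group is
$$
G=\bigl\langle M,t\ \big|\ [t_k,z_k]=1\ \text{ for all }k\ge1\bigr\rangle,\qquad S=\{h,c,e,z_0,t\}^{\pm1}.
$$
Since $h$ commutes with every $z_j$, induction shows that $t_k$ commutes with $A_k$. Sending $t$ to $h$ defines a retraction $G\to M$, so $M$ embeds in $G$.

\begin{prop}\label{NRH}
The group $G$ is not hyperbolic relative to any collection of proper subgroups.
\end{prop}

\begin{proof}
In a relatively hyperbolic group, each copy of $\Z^2$ lies in a maximal parabolic subgroup $P$. Moreover, there is a constant $K$ with
\begin{equation}\label{malnormal}
\sharp(P\cap gPg^{-1})>K\quad\Longrightarrow\quad g\in P .
\end{equation}
Indeed, the common stabilizer of two distinct horospheres acts freely on the nearest-point projection of one to the other, and these projections have uniformly bounded diameter \cite{Sis}.

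Suppose that $G$ is relatively hyperbolic, and let $P$ contain $\langle h,e\rangle\cong\Z^2$. Each generator of $M$ conjugates $h$ to $h$ or to $h^2$, so $M\le P$ by \eqref{malnormal}. Then $A_k\le P\cap t_kPt_k^{-1}$, so $t_k\in P$ once $2^k>K$. If $t_{k+1}\in P$, then $P\cap t_kPt_k^{-1}$ contains the element $t_kht_k^{-1}$ of infinite order, so $t_k\in P$. By descending induction $t\in P$, and $P=G$.
\end{proof}

The distortion of $h$ makes high powers of $t_k$ short. Put
$$
N_k=2^{2^k},\qquad L_k=7\cdot2^k,\qquad K_k=3\lambda^{-L_{k+1}}.
$$
We have $|t_k|<2^k$ and $|z|\le3k$ for $z\in A_k$. By binary expansion, $|h^i|\le3m$ if $|i|<2^m$. For $k\ge2$ we have $t_k^i=t_{k-1}h^it_{k-1}^{-1}$, and so
\begin{equation}\label{short}
|t_k^iz|\le2^k+3(2^k+1)+3k\le L_k\qquad(|i|\le N_k+2,\ z\in A_k).
\end{equation}
From now on $\lambda\ge0.995$. Then $\lambda^{-21}<1.12$ and $(2/1.12)^4>9$, whence
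\begin{equation}\label{numeric}
3K_k\lambda^{-L_k}=9\lambda^{-21\cdot2^k}\le N_k\qquad(k\ge2).
\end{equation}

\subsection{A hierarchy of HNN extensions}
Fix $n$, and let $G_n$ be the group obtained by imposing only the relations $[t_k,z_k]=1$ with $k\le n$. For $g\in G_n$, write $|g|$ for the length of its image in $G$. We use only \eqref{short}, the bound on $A_n$, and the inequality $|xy|\le|x|+|y|$.

Define $H_{n+1}=M$ and $H_n=\langle M,t_n\mid[t_n,A_n]=1\rangle$. For $k<n$ let
$$
H_k=\bigl\langle H_{k+1},t_k\ \big|\ t_kht_k^{-1}=t_{k+1},\ [t_k,A_k]=1\bigr\rangle .
$$
By descending induction, $H_k$ is an HNN extension of $H_{k+1}$ with $t_kC_kt_k^{-1}=C_k'$, where $C_n=C_n'=A_n$ and
$$
C_k=\langle h\rangle\times A_k\le M,\qquad C_k'=\langle t_{k+1}\rangle\times A_k\qquad(k<n).
$$
Here we use that $t_{k+1}$ is the stable letter of $H_{k+1}$, so none of its non-trivial powers lies in $M$. This also shows that $C_k\cap C_k'=A_k$. The group $H_k$ is generated by $M$ and $t_k$, and $H_1=G_n$ by Tietze transformations.

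Let $T_k$ be the Bass--Serre tree of $H_k$. Its vertices are the cosets $gH_{k+1}$, its \emph{root} is $H_{k+1}$, and the edge $gC_k'$ goes from $gH_{k+1}$ to $gt_kH_{k+1}$. An \emph{axis} is a coset $g\langle t_k\rangle A_k$. It determines a coherently oriented line in $T_k$, with vertices $gt_k^iH_{k+1}$. The \emph{base axis} is $\langle t_k\rangle A_k$.

\begin{lem}\label{axes}
Two consecutive edges of $T_k$ lie on at most one axis.
\end{lem}

\begin{proof}
If they lie on two axes, we can choose representatives $g,g'$ with $gC_k'=g'C_k'$ and $gt_k^{-1}C_k'=g't_k^{-1}C_k'$. Then $g^{-1}g'\in C_k'\cap t_k^{-1}C_k't_k=C_k'\cap C_k=A_k$.
\end{proof}

\subsection{Construction of a Lipschitz function}
For a function $u:H_k\to\mathbb R$ which is constant on the cosets $gM$, put $\partial u(g)=u(gt_k)-u(g)$. This is constant on the cosets $gA_k$.

\begin{prop}\label{potential}
For each $1\le k\le n$ there is a function $u:H_k\to\mathbb R$, constant on the cosets $gM$, such that
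$$
\partial u(1)=1,\qquad\partial u=0\ \text{ outside }H_{k+1},\qquad|\partial u(g)|\le K_k\lambda^{|g|}\ \text{ for all }g\in H_k.
$$
\end{prop}

The point is that $K_k$ does not depend on $n$.

\begin{proof}
We use descending induction on $k$. For $k=n$, the vertices of $T_n$ are the cosets $gM$. Let $u$ be the indicator function of the half-tree beyond the edge $A_n$. Then $\partial u$ is the indicator function of $A_n$, and the bound holds since $|z|\le3n$ on $A_n$.

Suppose that $u$ is given for some $k\ge2$. Write $H=H_{k+1}$, $s=t_k$, $N=N_k$ and $L=L_k$. In $H_{k-1}$ the element $s$ becomes conjugate into $M$, so we first need a function with equal values at the two ends of every axis.

\textbf{Step 1: cancelling the periods.}
For each vertex $B$ of $T_k$ we shall choose an element $g_B\in B$ and a real number $f(B)$, and set
$$
w(g)=\sum_Bf(B)\bigl(u(g_B^{-1}g)-u(g_B^{-1})\bigr).
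$$
The coboundary of the term indexed by $B$ is supported in the coset $B$. As $g$ is a finite word in $M$ and $s$, only finitely many terms are non-zero at $g$. So $w$ is well defined and constant on the cosets $gM$, and
\begin{equation}\label{dw}
\partial w(x)=f(B)\,\partial u(g_B^{-1}x)\quad(x\in B),\qquad\text{in particular }\ \partial w(g_B)=f(B).
\end{equation}
The choices are as follows.
\begin{itemize}
\item[(i)] For $B=s^iH$ on the base axis, take $g_B=s^i$. Put $f(B)=1/N$ if $0\le i<N$, $f(B)=-1/N$ if $-N\le i<0$, and $f(B)=0$ otherwise.
\item[(ii)] For every other axis, fix a representative $g$ such that $gH$ is its vertex nearest to the root, and let
$$
\tau=\partial w(gs^{-1})+\partial w(g)+\partial w(gs).
$$
For $B=gs^iH$ with $|i|\ge2$, take $g_B=gs^i$. Put $f(B)=-\tau/N$ if $2\le i\le N+1$, and $f(B)=0$ otherwise.
\item[(iii)] For all remaining vertices put $f(B)=0$, with $g_B$ arbitrary.
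\end{itemize}
These rules do not conflict. In (ii), the last two edges of the path from the root to $B$ lie on the given axis. By Lemma \ref{axes}, this axis is determined by $B$, and $B$ is not on the base axis. By \eqref{dw}, $\tau$ depends only on choices at vertices closer to the root than $B$. So the rules define $f$ by induction on the distance to the root.

Along each axis, $i\mapsto\partial w(gs^i)$ is finitely supported and has sum zero.

\textbf{Step 2: the estimate.}
We claim that $K_k|f(B)|\le\lambda^{|g_B|}$ for all $B$. By \eqref{dw}, this inequality for $B$ implies
\begin{equation}\label{wbound}
|\partial w(x)|\le\lambda^{|g_B|+|g_B^{-1}x|}\le\lambda^{|x|}\qquad(x\in B).
\end{equation}
We may assume $f(B)\ne0$. In case (i), $K_k/N\le\lambda^L\le\lambda^{|g_B|}$ by \eqref{numeric} and \eqref{short}. In case (ii), \eqref{short} gives $|g_B|\le|gs^j|+L$ for $|j|\le1$. By induction \eqref{wbound} holds at these three points, so $|\tau|\le3\lambda^{|g_B|-L}$. The claim follows from \eqref{numeric}.

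For $x\in H_k$, let $w_\infty(x)$ be the value of $w(xs^i)$ for large $i$. It depends only on the axis of $x$, and $w_\infty(1)-w(1)=1$ by (i). We show that
\begin{equation}\label{tail}
|w_\infty(x)-w(x)|\le3\lambda^{-L}\lambda^{|x|}=K_{k-1}\lambda^{|x|}.
\end{equation}
If $x=s^iz$ with $z\in A_k$, the left side equals $\max\{0,1-|i|/N\}$, and \eqref{short} applies. Otherwise write $x=gs^iz$ with $g$ as in (ii). The left side is $|\sum_{j\ge i}\partial w(gs^j)|$. Since the total sum is zero, this vanishes unless $0\le i\le N+1$. In that range it is at most
$$
\sum_{|j|\le1}|\partial w(gs^j)|\le\sum_{|j|\le1}\lambda^{|gs^j|}\le3\lambda^{|x|-L},
$$
by \eqref{wbound} and \eqref{short}. This proves \eqref{tail}.

\textbf{Step 3: extension to $H_{k-1}$.}
Put $r=t_{k-1}$, and define $u'=w$ on $H_k$. For $y\in H_{k-1}\setminus H_k$, consider the first edge of the path in $T_{k-1}$ from the root $H_k$ to $yH_k$.
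\begin{itemize}
\item If it points away from the root, it ends at $xrH_k$, where $x\in H_k$ is determined modulo $C_{k-1}'=\langle s\rangle\times A_{k-1}$. Set $u'(y)=w_\infty(x)$.
\item If it points towards the root, it starts at $xr^{-1}H_k$, where $x\in H_k$ is determined modulo $C_{k-1}\le M$. Set $u'(y)=w(x)$.
\end{itemize}
Thus $u'$ is well defined and constant on the cosets $yM$. We compute $\partial u'(y)=u'(yr)-u'(y)$. If $y\in H_k$, it equals $w_\infty(y)-w(y)$. If $yr\in H_k$, it is zero by the second rule. In the remaining case $yH_k$ and $yrH_k$ lie in the same branch at the root, and it is again zero. By \eqref{tail}, $u'$ has the required properties for $k-1$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmEx}}
In view of Proposition \ref{NRH}, it remains to show that $\pGf$ is non-trivial. Let $p$ be an edge path in the Cayley graph of $G$ from a point of $M$ to a point of $tM$. Since $G$ is the direct limit of the groups $G_n$, for large $n$ the path $p$ lifts to a path in $G_n$ from $M$ to $tM$.

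Take $u$ from Proposition \ref{potential} with $k=1$. Along the lift, $u$ changes by $u(t)-u(1)=1$ in total. It does not change along edges labelled by generators of $M$. Along an edge $[g,gt]$ it changes by at most $K_1\lambda^{|g|}$, which is at most $K_1$ times the Floyd length of the corresponding edge of $p$. Therefore
$$
\rho_1(M,tM)\ge1/K_1=\lambda^{28}/3 .
$$
The infinite sets $M$ and $tM$ thus accumulate at distinct points of $\pGf$. As $G$ is not virtually cyclic, $\pGf$ has at least three points. Since $(1+n)^{-2}\succ0.995^n$, the same argument applies to the scaling function $(1+n)^{-2}$. \qed

\begin{rem}
This group contains $\Z^2$, so it is not hyperbolic. By Theorems \ref{ThmP} and \ref{ThmH}, for $\lambda\ge0.995$ its Floyd boundary has dimension $Q$, positive and finite packing measure $\Pm^Q$, and $\Hm^Q(\pGf)=0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BJ} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997), 1--39.

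\bibitem{Bu} D. Burago, \emph{Periodic metrics}, Adv. Soviet Math. \textbf{9} (1992), 205--210.

\bibitem{CS} F. Cerocchi and A. Sambusetti, \emph{Quantitative Bounded Distance Theorem and Margulis' Lemma for $\Z^n$ actions with applications to homology}, arXiv:1412.6516.

\bibitem{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. \textbf{159} (1993), 241--270.

\bibitem{DM} S. Das and M. Mj, \emph{Controlled Floyd separation and non relatively hyperbolic groups}, arXiv:1408.0879.

\bibitem{Du} M. Dunwoody, \emph{An inaccessible group}, Geometric group theory, Vol. 1, London Math. Soc. Lecture Note Ser. 181, 1993, 75--78.

\bibitem{DY} M. Dussaule and W. Yang, \emph{The Hausdorff dimension of the harmonic measure for relatively hyperbolic groups}, arXiv:2010.07671.

\bibitem{Fl} W. Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. \textbf{57} (1980), 205--218.

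\bibitem{Ge} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. \textbf{22} (2012), 1361--1399.

\bibitem{GP} V. Gerasimov and L. Potyagailo, \emph{Quasi-isometric maps and Floyd boundaries of relatively hyperbolic groups}, J. Eur. Math. Soc. \textbf{15} (2013), 2115--2137.

\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{Ju} J. Justin, \emph{Groupes et semi-groupes \`a croissance lin\'eaire}, C. R. Acad. Sci. Paris S\'er. A \textbf{273} (1971), 212--214.

\bibitem{Ka} A. Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra \textbf{31} (2003), 5361--5376.

\bibitem{KO} D. M. Kim and H. Oh, \emph{Global shadow estimates and Hausdorff measure criteria in higher rank}, arXiv:2606.19779.

\bibitem{Le} I. Levcovitz, \emph{Thick groups have trivial Floyd boundary}, Proc. Amer. Math. Soc. \textbf{148} (2020), 513--521.

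\bibitem{Mi} A. Minasyan, \emph{New examples of groups acting on real trees}, J. Topol. \textbf{9} (2016), 192--214.

\bibitem{MY} M. Mj and W. Yang, \emph{Hausdorff dimension of non-conical and Myrberg limit sets}, arXiv:2506.04955.

\bibitem{OOS} A. Olshanskii, D. Osin and M. Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. \textbf{13} (2009), 2051--2140.

\bibitem{Os} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no. 843.

\bibitem{Pa} S. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem{PY} L. Potyagailo and W. Yang, \emph{Hausdorff dimension of boundaries of relatively hyperbolic groups}, Geom. Topol. \textbf{23} (2019), 1779--1840; arXiv:1609.01763.

\bibitem{RY} L. Ron-George and A. Yadin, \emph{Groups with finitely many Busemann points}, preprint, 2023.

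\bibitem{Sim} D. Simmons, \emph{On interpreting Patterson--Sullivan measures of geometrically finite groups as Hausdorff and packing measures}, arXiv:1408.4664.

\bibitem{Sis} A. Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. \textbf{59} (2013), 165--181.

\bibitem{Su} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. \textbf{153} (1984), 259--277.

\bibitem{Y1} W. Yang, \emph{Patterson--Sullivan measures and growth of relatively hyperbolic groups}, arXiv:1308.6326.

\bibitem{Y2} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), no. 23, 7259--7323.

\end{thebibliography}

\end{document}
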